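\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\cI}{\mathcal I}
\newcommand{\norm}[1]{\lVert #1\rVert}

\begin{document}

\title{Spike blocks and the $L^1$ edge of the return times theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bourgain's return times theorem concerns the averages
$N^{-1}\sum_{n\le N}f(T^nx)g(S^ny)$ with $f\in L^p$ and $g\in L^q$. It is known
to hold well beyond the range of H\"older's inequality when $p>1$, and to fail
when $p=q=1$. We settle all remaining cases with $p=1$: the theorem fails for
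every $q<\infty$, in every nonatomic ergodic system. The function $g$ can be taken
in any prescribed Orlicz class, and for a given $q$ the function $f$ can be taken
in $L(\log L)^c$ for all $c<1/(2q)$. The proof adapts Ho's spike blocks for
lacunary dilates: a rare digit, shared by a long run of return times, controls a
whole average.

For nonnegative independent identically distributed weights and $1<q<\infty$, we
find a necessary and sufficient condition on the law. For every $1\le q<\infty$,
the optimal moment condition on such weights is $L(\log\log L)^{1/q}$.
\end{abstract}

\maketitle

\section{Introduction}

By a \emph{system} we mean an ergodic invertible measure-preserving
transformation of a nonatomic standard probability space. Given weights
$w=(w_n)_{n\ge1}$ and a measure-preserving map $S$ of a probability space
$(Y,\nu)$, write
\[
        W_Ng(y)=\frac1N\sum_{n\le N}w_n\,g(S^ny).
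\]
We call $w$ \emph{good for $L^q$} if $W_Ng$ converges almost everywhere for every
such $S$ and every $g\in L^q(Y)$. We call a nonnegative $w$ \emph{bad} for a
class of functions if every system $(Y,\nu,S)$ carries a nonnegative $g$ in that
class with $\limsup_NW_Ng=+\infty$ almost everywhere.

Bourgain's return times theorem \cite{Bo,BFKO} states that if $(X,\mu,T)$ is a
system, $f\in L^p(X)$, $1\le p\le\infty$, and $1/p+1/q\le1$, then the sequence
$(f(T^nx))$ is good for $L^q$ for almost every $x$. The restriction on the
exponents comes from H\"older's inequality. Deciding for which other pairs
$(p,q)$ the conclusion holds is the problem of \emph{breaking the duality}; see
the survey \cite{AP}. Assani \cite{As} obtained all $p,q>1$ when the weights are
independent. For general systems, Demeter, Lacey, Tao and Thiele \cite{DLTT}
proved the theorem for $p>1$ and $q\ge2$, and Demeter \cite{De} extended it to
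$p,q>1$ with $1/p+1/q<3/2$. For deterministic Besicovitch weights the duality
cannot be broken \cite{DJ}.

In the other direction, Assani, Buczolich and Mauldin \cite{ABM} disproved the
theorem for $p=q=1$, by showing that the single term $f(T^Nx)g(S^Ny)/N$ need not
tend to zero. That obstruction disappears if $f\in L\log\log L$ \cite{DQ}. It also
disappears if $q>1$, because $\sum_n|f(T^nx)/n|^q$ is finite almost everywhere
for every $f\in L^1$. As far as we know, no pair $(1,q)$ with $1<q<\infty$ has
been decided, even for independent weights. We decide all of them.

\subsection{Main results}

The first theorem shows that at $p=1$ the duality cannot be broken at all.

\begin{theorem}[Failure on the edge $p=1$]\label{thm:edge}
Let $(X,\mu,T)$ be a system.
\begin{enumerate}
\item[(a)] For every nondecreasing $\Psi\colon[0,\infty)\to[0,\infty)$ there is a
nonnegative $f\in L^1(X)$ such that, for almost every $x$, the sequence
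$(f(T^nx))$ is bad for the class $\{g:\int\Psi(g)<\infty\}$.
\item[(b)] For every $1\le q<\infty$ there is a nonnegative $f$, belonging to
$L(\log L)^c$ for all $0\le c<1/(2q)$, such that $(f(T^nx))$ is bad for $L^q$ for
almost every $x$.
\end{enumerate}
\end{theorem}

With $\Psi(s)=e^s$, part (a) gives one $f\in L^1$ that defeats all finite $q$.
Together with Bourgain's theorem, this shows that the return times theorem holds
for the pair $(1,q)$ if and only if $q=\infty$. Part (b) is also new for $q=1$,
where it gives divergence although the individual terms tend to zero.

For independent weights we have a complete answer when $q>1$. Recall that
$\ell^{q,\infty}$ consists of the sequences $(x_j)$ with
$\sup_{t>0}t^q\#\{j:|x_j|>t\}<\infty$.

\begin{theorem}[Exact criterion for independent weights]\label{thm:iid}
Let $1<q<\infty$, let $w_1,w_2,\dots$ be independent, identically distributed,
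nonnegative and integrable, and put
\[
        \theta_j=\E\bigl[w_1;\ 2^j/j<w_1\le2^j\bigr].
\]
If $(\theta_j)\in\ell^{q,\infty}$, then $w$ is almost surely good for $L^q$.
Otherwise $w$ is almost surely bad for $L^q$.
\end{theorem}

In terms of moments the answer takes the following form, which includes $q=1$.

\begin{theorem}[Optimal moment condition]\label{thm:moment}
Let $1\le q<\infty$.
\begin{enumerate}
\item[(a)] Independent identically distributed nonnegative weights with
\[
        \E\bigl[w_1\bigl(\log\log(e^e+w_1)\bigr)^{1/q}\bigr]<\infty
\]
are almost surely good for $L^q$.
\item[(b)] If $\Phi\colon[0,\infty)\to[0,\infty)$ satisfies
$\Phi(s)=o(s(\log\log s)^{1/q})$ as $s\to\infty$, then there are such weights,
with $\E w_1<\infty$ and $\E\Phi(w_1)<\infty$ in place of the condition in
\textup{(a)}, that are almost surely bad for $L^q$.
\end{enumerate}
\end{theorem}

Thus general stationary weights need a power of the logarithm, while independent
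ones need only a power of the iterated logarithm. Theorem~\ref{thm:moment} may be
compared with Talagrand's $L\log\log L$ criterion for the uniform convergence of
$\sum_nw_ne^{int}/n$ with symmetric independent coefficients \cite{Ta}.

\subsection{Overview of the construction}

We outline the proof of Theorem~\ref{thm:edge}. Below, $\norm{s}$ is the distance
from a real number $s$ to the nearest integer.

\medskip\noindent\emph{Trials.}
A trial is a set of times carrying a fixed share of the weight in some average
$W_N$. Suppose we have $R$ trials and one frequency $\alpha$ such that $n\alpha$
is close to $r/R$ throughout the $r$th trial. Under rotation by $\alpha$, every
starting point then has a trial that lands entirely in a fixed arc of length
$4/R$. A function of very small support therefore has a large average everywhere.
Since all terms are nonnegative, the other times cannot cancel this gain.

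\medskip\noindent\emph{One rare digit, counted many times.}
The difficulty is that the weights are stationary, so almost every starting point
must see $R$ such trials ahead of it. We cut time into cells of length $H$ and put
one spike of height $H$ in each cell. The position of the spike in its cell is
written with $R$ disjoint windows of $D$ digits, and exactly one digit in each
window is nonzero. In window $j$ this digit stays fixed for $4^j$ consecutive
cells and then moves on. A given digit is thus nonzero in only one cell out of
$D$, but when it is nonzero, it is so for a whole run of cells. The $j$th trial is
such a run, lying just ahead of the starting point. The frequency $\alpha$ reads
one digit in each window.

\medskip\noindent\emph{The exponent $1/(2q)$.}
A trial must mostly avoid the $R-1$ digits selected for the other trials, so we
take $D\asymp R$. This uses about $R^2$ digits, and $\log H\asymp R^2\log R$. The
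gain in $L^q$ is $R^{1/q}$, which is roughly $(\log H)^{1/(2q)}$.

\medskip\noindent\emph{Independent weights.}
Random spikes of height $H$ share no digits, and their phases can be prescribed
only for about $\log H$ of them at once. These fill about $\log\log H$ dyadic
scales, which gives the gain $(\log\log H)^{1/q}$. At larger scales Fourier decay
takes over, and this yields the matching positive results.

\medskip\noindent\emph{Relation to earlier constructions.}
The scheme is adapted from Ho's counterexamples for lacunary dilates \cite{Ho},
which in turn go back to Marstrand \cite{Ma}. From \cite{Ho} we take the rare
digit event counted by every term of a trial, the disjoint digit windows, the
geometric growth of trial lengths, and the use of a pointwise lower bound on
everything else. There the sampling times can be chosen freely. Here they must be
return times, and Lemma~\ref{lem:block} is the new step that makes this possible.

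Sending different blocks of times to different arcs is a device of Jones and
Wierdl \cite{JW}; see also \cite{MRW}. Prescribing the phases of finitely many
point masses is as old as Kolmogorov's divergent Fourier series \cite{Ko}. The
exponent $1/4$ in Theorem~\ref{thm:edge}(b) for $q=2$ also appears in the lower
bound of \cite{BKO} for Bourgain's multi-frequency maximal operator. Our positive
result at $q=1$ uses the decomposition by heights of Seeger, Tao and Wright
\cite{STW} and Christ \cite{Ch}, and the autocorrelation method of Urban and
Zienkiewicz \cite{UZ} and LaVictoire \cite{La}.

\medskip\noindent\emph{Organization.}
Section~\ref{sec:trials} shows how trials produce divergence, and
Section~\ref{sec:blocks} builds the spike block and proves
Theorem~\ref{thm:edge}. Section~\ref{sec:div} proves the negative halves of
Theorems~\ref{thm:iid} and~\ref{thm:moment}. The positive halves are proved in
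Sections~\ref{sec:conv} and~\ref{sec:one}. Section~\ref{sec:questions} lists what
remains open.

\section{Trials and stages}\label{sec:trials}

We use Rokhlin's lemma: for every system $(Y,\nu,S)$, every $M\ge1$ and every
$\varepsilon>0$, there is a set $Y_0$ whose images $S^mY_0$, $0\le m<M$, are
disjoint and cover all but measure $\varepsilon$ of $Y$. These images are the
\emph{levels} of a \emph{tower} of height $M$.

\begin{definition}[Stage]\label{def:stage}
Let $w$ be nonnegative. A \emph{stage} of size $R$ and strength $t>0$ for $w$
consists of positive integers $N_1,\dots,N_R$, sets
$\cI_r\subset\{1,\dots,N_r\}$, called \emph{trials}, and real numbers
$\alpha,\beta$ such that, for $1\le r\le R$,
\begin{gather}
        \sum_{n\in\cI_r}w_n\ge tN_r,\label{eq:mass}\\
        \norm{n\alpha-\beta-r/R}\le 1/R\qquad(n\in\cI_r).\label{eq:phase}
\end{gather}
\end{definition}

\begin{lemma}[A small hitting set]\label{lem:hit}
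Given a stage of size $R$, a system $(Y,\nu,S)$ and $\varepsilon>0$, there is a
set $E\subset Y$ with $\nu(E)\le4/R$ and the following property. For every $y$
outside a set of measure at most $\varepsilon$, there is an $r$ such that
$S^ny\in E$ for all $n\in\cI_r$.
\end{lemma}

\begin{proof}
Put $N=\max_rN_r$. Take a tower of height $M>2N/\varepsilon$ that omits measure at
most $\varepsilon/2$. For $\gamma\in[0,1)$ let
\[
        Z_\gamma=\{0\le m<M:\norm{m\alpha-\gamma}\le2/R\}.
\]
The mean of $|Z_\gamma|$ over $\gamma$ is at most $4M/R$. Fix $\gamma$ with
$|Z_\gamma|\le4M/R$, and let $E$ be the union of the levels indexed by $Z_\gamma$.
Then $\nu(E)\le4/R$.

Outside measure $\varepsilon$, the point $y$ lies on a level $m<M-N$. Choose $r$
with $\norm{m\alpha+\beta+r/R-\gamma}\le1/R$. By \eqref{eq:phase}, $m+n\in Z_\gamma$
for every $n\in\cI_r$.
\end{proof}

\begin{proposition}[Divergence criterion]\label{prop:master}
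Suppose that, for all large $k$, the nonnegative sequence $w$ has a stage of size
$R_k$ and strength $t_k$. If $\Psi\ge0$ is nondecreasing and
\begin{equation}\label{eq:budget}
        \sum_k\frac{1+\Psi(k/t_k)}{R_k}<\infty,
\end{equation}
then $w$ is bad for the class $\{g:\int\Psi(g)<\infty\}$.
\end{proposition}

\begin{proof}
Fix a system. Let $E_k$ be given by Lemma~\ref{lem:hit} for the $k$th stage, with
$\varepsilon=2^{-k}$, and set $g=\sup_k(k/t_k)\1_{E_k}$. Almost every point lies in
only finitely many $E_k$. So $g$ is finite almost everywhere, and
\[
        \int\Psi(g)\,d\nu\le\Psi(0)+\sum_k\frac{4\Psi(k/t_k)}{R_k}<\infty.
\]
By the Borel--Cantelli lemma, for almost every $y$ and all large $k$, some trial
of stage $k$ lands entirely in $E_k$. At the endpoint $N_r$ of that trial,
\eqref{eq:mass} gives $W_{N_r}g(y)\ge k$. Each $W_Ng(y)$ is finite, so
$\limsup_NW_Ng(y)=+\infty$.
\end{proof}

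\section{Stationary spike blocks}\label{sec:blocks}

\begin{lemma}[The spike block]\label{lem:block}
Let $(X,\mu,T)$ be a system, $R\ge2$ an integer, $\varepsilon>0$, and
$H=R^{18R^2}$. There is a set $F\subset X$ with $\mu(F)\le1/H$ such that, for every
$x$ outside a set of measure at most $\varepsilon$, the sequence
$(H\1_F(T^nx))_{n\ge1}$ has a stage of size $R$ and strength $1/6$.
\end{lemma}

\begin{proof}
Put $D=6R$ and $Q=R^3$, so that $H=Q^{RD}$. For $i\ge0$ and $1\le l\le R$ define
\[
        e_l(i)=(l-1)D+\bigl(\lfloor i/4^l\rfloor\bmod D\bigr),
        \qquad
        p_i=iH+\sum_{l=1}^RQ^{e_l(i)},
\]
with residues taken in $\{0,\dots,D-1\}$. The last sum is at most $RQ^{RD-1}<H$,
so $p_i$ lies in the cell $[iH,(i+1)H)$.

Take a tower that omits measure at most $\varepsilon/2$ and whose height $M$ is a
multiple of $H$ larger than $6\cdot4^RH/\varepsilon$. Let $F$ be the union of the
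levels $p_i<M$. Then $\mu(F)\le1/H$. Outside measure $\varepsilon$, the point $x$
lies on a level $v<M-3\cdot4^RH$. Fix such an $x$, and put $u=\lfloor v/H\rfloor$
and $u_l=\lfloor u/4^l\rfloor$.

\medskip\noindent\emph{The trials.}
For $1\le j\le R$ let $B_j=\{i:\lfloor i/4^j\rfloor=u_j+2\}$. This set has $4^j$
elements, and
\begin{equation}\label{eq:Bj}
        u+4^j<i<u+3\cdot4^j\qquad(i\in B_j).
\end{equation}
Say that $i$ \emph{fires} in window $l$ if
$\lfloor i/4^l\rfloor\equiv u_l+2\pmod D$. Every $i\in B_j$ fires in window $j$.

If $l>j$, then \eqref{eq:Bj} gives $\lfloor i/4^l\rfloor-u_l\in\{0,1\}$, so no
$i\in B_j$ fires in window $l$. If $l<j$, then \eqref{eq:Bj} gives
\[
        4\le\lfloor i/4^l\rfloor-u_l\le3\cdot4^{j-l}.
\]
At most $3\cdot4^{j-l}/D$ integers in this range are congruent to $2$ modulo $D$,
and each corresponds to $4^l$ values of $i$. Thus at most $3\cdot4^j/D$ elements of
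$B_j$ fire in window $l$. Since $3R/D=1/2$, the set $B_j'$ of those $i\in B_j$
that fire only in window $j$ has at least $4^j/2$ elements. Define
\[
        \cI_j=\{p_i-v:i\in B_j'\},\qquad N_j=3\cdot4^jH.
\]
By \eqref{eq:Bj}, $\cI_j\subset\{1,\dots,N_j\}$. For $n\in\cI_j$ we have $v+n<M$
and $T^nx\in F$. The total weight of $\cI_j$ is therefore at least
$4^jH/2=N_j/6$, which is \eqref{eq:mass}.

\medskip\noindent\emph{The frequency.}
Put
\[
        e_m^*=(m-1)D+\bigl((u_m+2)\bmod D\bigr),
        \qquad
        \alpha=\sum_{m=1}^R\frac mR\,Q^{-e_m^*}.
\]
Since $e_m^*<RD$ and $R$ divides $Q$, the number $H\alpha$ is an integer. Hence
\[
        p_i\alpha\equiv\sum_{l=1}^R\sum_{m=1}^R\frac mR\,Q^{e_l(i)-e_m^*}\pmod1.
\]
Terms with a positive exponent are integers. Terms with a negative exponent add up
to at most $R^2/Q=1/R$. The exponent is zero exactly when $l=m$ and $i$ fires in
window $l$. For $i\in B_j'$ this happens only for $l=m=j$, so
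$\norm{p_i\alpha-j/R}\le1/R$. This is \eqref{eq:phase} with $\beta=-v\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:edge}]
Let $\lambda_k>0$ be summable, and let $R_k\ge2^k$ be integers. Take $F_k$ and
$H_k$ from Lemma~\ref{lem:block} with $R=R_k$ and $\varepsilon=2^{-k}$, and set
\[
        f=\sup_k\lambda_kH_k\1_{F_k}.
\]
Then $\int f\le\sum_k\lambda_k<\infty$, and the supremum is attained almost
everywhere. By the Borel--Cantelli lemma, for almost every $x$ and all large $k$,
the sequence $(f(T^nx))$ has a stage of size $R_k$ and strength $t_k=\lambda_k/6$.
It remains to verify \eqref{eq:budget}.

For (a), take $\lambda_k=2^{-k}$ and $R_k\ge2^k(1+\Psi(6k2^k))$.

For (b), take $\Psi(s)=s^q$, $R_k=2^{k^2}$ and $\lambda_k=k2^kR_k^{-1/q}$. Then
$\Psi(k/t_k)/R_k=6^q2^{-kq}$, so \eqref{eq:budget} holds. Moreover
\[
        \int f\log^c(e+f)\,d\mu
        \le\sum_k\lambda_k\log^c(e+\lambda_kH_k)
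        \ll\sum_kk2^kR_k^{-1/q}(R_k^2\log R_k)^c,
\]
and the last series converges whenever $2c<1/q$.
\end{proof}

\section{Independent weights: divergence}\label{sec:div}

From now on the $w_n$ are independent, identically distributed, nonnegative and
integrable. Let $\Delta_j$ be the set of integers in $(2^{j-1},2^j]$, and write
$j(n)=j$ for $n\in\Delta_j$. For $a>0$ define
\[
        \widehat\theta_j(a)=2^{1-j}\sum_{n\in\Delta_j}w_n
        \1_{\{2^jj^{-a}<w_n\le2^j\}},
        \qquad
        \theta_j(a)=\E\,\widehat\theta_j(a).
\]
Thus $\theta_j(1)=\theta_j$, and $\theta_j(a)\to0$ by dominated convergence.

\begin{lemma}[Stability of the criterion]\label{lem:stable}
Let $1<q<\infty$ and $a>0$. Almost surely $\widehat\theta_j(a)\to0$, and
$\widehat\theta(a)\in\ell^{q,\infty}$ if and only if $\theta\in\ell^{q,\infty}$.
\end{lemma}

\begin{proof}
Let $r=\min(q,2)$. The von Bahr--Esseen inequality \cite{vBE} states that
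$\E|\sum\xi_n|^r\le2\sum\E|\xi_n|^r$ for independent mean-zero variables. It gives
\[
        \sum_j\E|\widehat\theta_j(a)-\theta_j(a)|^r
        \ll\sum_j2^{j(1-r)}\E[w_1^r;\,w_1\le2^j]\ll\E w_1.
\]
So $\widehat\theta(a)-\theta(a)\in\ell^q$ almost surely.

It remains to show that membership of $\theta(a)$ in $\ell^{q,\infty}$ does not
depend on $a$. Since $\theta_j(a)$ is nondecreasing in $a$, it suffices to pass
from $a$ to $3a/2$. Put $j'=j-\lfloor a\log_2j\rfloor$. For large $j$ we have
$2^{j'}\ge2^jj^{-a}$ and $2^{j'}(j')^{-a}\le2^jj^{-3a/2}$, and hence
\[
        \theta_j(3a/2)\le\theta_j(a)+\theta_{j'}(a).
\]
The map $j\mapsto j'$ is eventually at most two-to-one, which finishes the proof.
\end{proof}

Call $n\in\Delta_j$ \emph{heavy} if $w_n>2^jj^{-1/4}$.

\begin{lemma}[Heavy times have free phases]\label{lem:free}
Almost surely there is a $j_0$ with the following property. For every finite set
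$\Lambda$ of heavy integers larger than $2^{j_0}$ and all real numbers $\tau_n$,
there is an $\alpha$ with $\norm{n\alpha-\tau_n}\le1/j(n)$ for all $n\in\Lambda$.
\end{lemma}

\begin{proof}
The expected number of heavy $n\le2^J$ is at most
\[
        \sum_{j\le J}2^{j-1}\Pr(w_1>2^jJ^{-1/4})\le J^{1/4}\E w_1.
\]
Apply Markov's inequality at the level $\sqrt{J/2}$ and the Borel--Cantelli lemma
along $J=2^m$. We find that almost surely, for all large $j$,
\begin{equation}\label{eq:few}
        \#\{n\le2^j:n\text{ is heavy}\}\le\sqrt j.
\end{equation}

Call $n\in\Delta_j$ \emph{dependent} if there are at most $\sqrt j$ heavy integers
$m<n$ and these satisfy $cn=\sum_mc_mm$ for some integers $1\le c\le j^5$ and
$|c_m|\le j^5$. This event is determined by $w_1,\dots,w_{n-1}$. Every dependent
$n\in\Delta_j$ is built from the first $\lfloor\sqrt j\rfloor$ heavy integers, so
there are at most $j^5(2j^5+1)^{\sqrt j}$ of them. Independently of the past, $n$
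is heavy with probability at most $2^{-j}j^{1/4}\E w_1$. The expected number of
integers that are both heavy and dependent is therefore finite. Choose $j_0$ so
that none of them exceeds $2^{j_0}$ and \eqref{eq:few} holds for $j\ge j_0$.

Let $\Lambda$ be as in the statement, and put $D_n=j(n)^5$. A relation
$\sum_{n\in\Lambda}c_nn=0$ with integers $|c_n|\le D_n$ must be trivial, since
otherwise the largest $n$ with $c_n\ne0$ would be dependent. Let
$K_D(s)=\sum_{|c|<D}(1-|c|/D)e^{2\pi ics}\ge0$ be the Fej\'er kernel, and put
\[
        P(\alpha)=\prod_{n\in\Lambda}K_{D_n}(n\alpha-\tau_n).
\]
The absence of relations gives $\int_0^1P=1$ and
\[
        \int_0^1P(\alpha)\cos2\pi(n\alpha-\tau_n)\,d\alpha=1-1/D_n
        \qquad(n\in\Lambda).
\]
Since $1-\cos2\pi s\ge8\norm{s}^2$, it follows from \eqref{eq:few} that
\[
        \int_0^1P(\alpha)\sum_{n\in\Lambda}j(n)^2\norm{n\alpha-\tau_n}^2\,d\alpha
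        \le\frac18\sum_{j\ge1}j^{-5/2}<1.
\]
For some $\alpha$ the inner sum is less than $1$, and this $\alpha$ works.
\end{proof}

\begin{proposition}[Stages from heavy times]\label{prop:bad}
Let $1\le q<\infty$. Almost surely, if $\widehat\theta(1/4)\notin\ell^{q,\infty}$,
then $w$ is bad for $L^q$.
\end{proposition}

\begin{proof}
Since $\widehat\theta_j(1/4)\to0$, the sets
$\mathcal J_t=\{j:\widehat\theta_j(1/4)>t\}$ are finite, and they are empty for
large $t$. We may therefore choose $t$ so that both $t^q|\mathcal J_t|$ and
$|\mathcal J_t|$ are as large as we like. Let $R=\lfloor|\mathcal J_t|/2\rfloor$,
which we may assume exceeds $j_0$, and let $j_1,\dots,j_R$ be the $R$ largest
elements of $\mathcal J_t$. Each of them exceeds $R$.

Let $\cI_r$ be the set of heavy integers in $\Delta_{j_r}$, and let $N_r=2^{j_r}$.
Then \eqref{eq:mass} holds with strength $t/2$. Lemma~\ref{lem:free}, with
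$\tau_n=r/R$ for $n\in\cI_r$, gives \eqref{eq:phase} with $\beta=0$. So for every
$k$ there is a stage with $R_k\ge2^k$ and $R_kt_k^q\ge2^kk^q$. Apply
Proposition~\ref{prop:master} with $\Psi(s)=s^q$.
\end{proof}

Lemma~\ref{lem:stable} and Proposition~\ref{prop:bad} prove the negative half of
Theorem~\ref{thm:iid}.

\begin{proof}[Proof of Theorem~\ref{thm:moment}\textup{(b)}]
For an increasing sequence of integers $R_k$, put
\[
        h_k=2^{2^{8R_k}},\qquad t_k=kR_k^{-1/q}.
\]
Since $\log\log h_k\le8R_k$, we can make $R_k$ grow so fast that $t_k\le2^{-k}$ and
$t_k\Phi(h_k)/h_k\le2^{-k}$. Let $w_1$ equal $h_k$ with probability $t_k/h_k$, and
$0$ with the remaining probability. Then $\E w_1$ and $\E\Phi(w_1)$ are finite.

Consider the $R_k$ scales $j=2^{8R_k}+i$ with $R_k<i\le2R_k$. They satisfy
$2^jj^{-1/4}<h_k\le2^j$. The number of $n\in\Delta_j$ with $w_n=h_k$ is binomial,
with mean $2^{i-1}t_k\ge2^{R_k}/R_k$. By Chebyshev's inequality, outside an event
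of probability $4R_k^22^{-R_k}$, all these counts are at least half their means.
In that case $\widehat\theta_j(1/4)\ge t_k/2$ at all $R_k$ scales. Almost surely
this happens for all large $k$. Since $R_kt_k^q=k^q\to\infty$, we get
$\widehat\theta(1/4)\notin\ell^{q,\infty}$, and Proposition~\ref{prop:bad} applies.
\end{proof}

\section{Independent weights: convergence for $q>1$}\label{sec:conv}

For functions on $\Z$, write $\sigma*g(y)=\sum_n\sigma(n)g(y+n)$, and let $Mg$ be
the centered Hardy--Littlewood maximal function. Put
\[
        \mu_j(n)=2^{-j}w_n\1_{\Delta_j}(n).
\]
Implied constants may depend on $q$, on the law of $w_1$ and on the realization
of $w$, but never on $g$. By the strong law, $\sup_j\norm{\mu_j}_1<\infty$ almost
surely. Since $\sum_j2^{j-1}\Pr(w_1>2^j)\le\E w_1$, almost surely we also have
\begin{equation}\label{eq:cap}
        w_n\le2^j\qquad\text{for all large }j\text{ and all }n\in\Delta_j.
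\end{equation}

\begin{lemma}[Reduction to a maximal inequality]\label{lem:reduce}
Let $1\le q<\infty$. Almost surely, if $g\mapsto\sup_{j\ge j_1}\mu_j*|g|$ is of
weak type $(q,q)$ on $\Z$ for some $j_1$, then $w$ is good for $L^q$.
\end{lemma}

\begin{proof}
Each $\mu_j$ acts boundedly on $\ell^q$, so we may take $j_1=1$. For $g\ge0$,
\[
        \frac1N\sum_{n\le N}w_ng(y+n)\le w_1g(y+1)+4\sup_j\mu_j*g(y).
\]
By Calder\'on's transference principle \cite{Ca}, $\sup_N|W_Ng|$ is then of weak
type $(q,q)$ for every measure-preserving $S$. So the functions $g$ for which
$W_Ng$ converges almost everywhere form a closed subset of $L^q$. This subset
almost surely contains $L^\infty$ for every $S$, by Bourgain's theorem for the pair
$(1,\infty)$ applied to the shift that generates $w$.
\end{proof}

\begin{lemma}[Fourier decay]\label{lem:fourier}
Let $1\le b\le2^j/j$. Let $\xi_n$, $n\in\Delta_j$, be independent real mean-zero
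variables with $|\xi_n|\le b$ and $\E\xi_n^2\le b\,\E w_1$. Outside an event of
probability $O(2^{-j})$,
\[
        \sup_\alpha\Bigl|2^{-j}\sum_{n\in\Delta_j}\xi_ne^{2\pi in\alpha}\Bigr|
        \ll\sqrt{jb2^{-j}},
\]
with constants depending only on $\E w_1$.
\end{lemma}

\begin{proof}
Fix $\alpha$, and apply Bernstein's inequality to the real and imaginary parts of
$\sum\xi_ne^{2\pi in\alpha}$ at the level $K\sqrt{jb2^j}$. Since $jb\le2^j$, each
part exceeds this level in absolute value with probability at most
$2\exp(-K^2j/(2\E w_1+K))$. For large $K$ this is at most $2\cdot16^{-j}$. Take a
union bound over $\alpha\in8^{-j}\Z/\Z$. Between consecutive such points the
normalized sum varies by $O(b4^{-j})$, which is negligible.
\end{proof}

\begin{proof}[Proof of the positive half of Theorem~\ref{thm:iid}]
Let $\kappa=\min(1/q,1-1/q)$, and fix $a>1+1/\kappa$. For large $j$, split
$\mu_j=\mu_j'+\mu_j''$ according to whether $w_n\le2^jj^{-a}$ or
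$2^jj^{-a}<w_n\le2^j$. By \eqref{eq:cap} there are no other terms. Let $g\ge0$.

The mean of $\mu_j'$ satisfies $(\E\mu_j')*g\ll Mg$. By Lemma~\ref{lem:fourier} and
the Borel--Cantelli lemma, $\sigma_j=\mu_j'-\E\mu_j'$ acts on $\ell^2$ with norm
$O(j^{(1-a)/2})$. It acts on $\ell^1$ and $\ell^\infty$ with bounded norm. By
interpolation its norm on $\ell^q$ is $O(j^{(1-a)\kappa})$, which is summable in
$j$. Hence $g\mapsto\sup_j\mu_j'*g$ is bounded on $\ell^q$.

The masses $s_j=\norm{\mu_j''}_1=\widehat\theta_j(a)/2$ lie in $\ell^{q,\infty}$, by
Lemma~\ref{lem:stable}. Since $q>1$, this gives $\sum_{j:\,s_j>t}s_j\ll t^{1-q}$ for
all $t>0$. We also have
\[
        \mu_j''*g\le1+\mu_j''*\bigl(g\1_{\{s_jg>1\}}\bigr).
\]
Markov's inequality now yields
\[
        \bigl|\{\sup_j\mu_j''*g>2\}\bigr|
        \le\sum_yg(y)\sum_{j:\,s_jg(y)>1}s_j\ll\sum_yg(y)^q.
\]
By homogeneity this is the weak type $(q,q)$ inequality, and
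Lemma~\ref{lem:reduce} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:moment}\textup{(a)} for $q>1$]
For $s>0$, the number of $j$ with $2^j/j<s\le2^j$ is $O(\log\log(e^e+s))$. By
Minkowski's inequality,
\[
        \norm{\theta}_{\ell^q}
        \ll\E\bigl[w_1\bigl(\log\log(e^e+w_1)\bigr)^{1/q}\bigr]<\infty.
\]
Now apply Theorem~\ref{thm:iid}.
\end{proof}

\section{The endpoint $q=1$}\label{sec:one}

Assume that $\E[w_1\log\log(e^e+w_1)]<\infty$. The weights $w_n\le2$ are controlled
by $M$. For $2\le i\le j$, let $\mu_{i,j}$ be the part of $\mu_j$ where
$2^{i-1}<w_n\le2^i$, and put
\[
        \sigma_{i,j}=\mu_{i,j}-\E\mu_{i,j},
        \qquad
        m_i=\E[w_1;\,2^{i-1}<w_1\le2^i]+i^{-2}.
\]
The hypothesis gives $\sum_im_i\log i<\infty$. Call a pair $(i,j)$ \emph{near} if
$2^{j-i}<i^8$, and \emph{far} otherwise.

\begin{lemma}[Estimates for the pieces]\label{lem:pieces}
Almost surely, the sum of $\norm{\mu_{i,j}}_1$ over the near pairs is finite, and
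all but finitely many far pairs satisfy:
\begin{enumerate}
\item[(a)] $\norm{\mu_{i,j}}_1\le m_i$;
\item[(b)] if $j\le8i$, then $\sigma_{i,j}$ acts on $\ell^2$ with norm
$O(\sqrt{i2^{i-j}})$;
\item[(c)] if $j>8i$, then $|\sum_n\sigma_{i,j}(n)\sigma_{i,j}(n+d)|\le2^{-9j/8}$
for all $d\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each $i$ occurs in $O(\log i)$ near pairs, so the sum over these pairs has finite
expectation.

For (a), $\norm{\mu_{i,j}}_1$ has mean at most $m_i-i^{-2}$ and variance at most
$2^{i-j}m_i$. So (a) fails with probability at most $i^42^{i-j}m_i$, which is
summable over the far pairs.

Part (b) follows from Lemma~\ref{lem:fourier} with $b=2^i$. The lemma applies
because $j\le8i\le i^8\le2^{j-i}$, and its exceptional probabilities are summable
over $i\le j$.

For (c), write $\sigma_{i,j}(n)=2^{-j}\xi_n$. By symmetry we may assume
$0<d<2^j$. The products $\xi_n\xi_{n+d}$ are martingale differences bounded by
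$4^i\le2^{j/4}$. By Azuma's inequality, their sum exceeds $2^{7j/8}$ in absolute
value with probability at most $2\exp(-2^{j/4}/2)$. This is summable over $d$, $i$
and $j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:moment}\textup{(a)} for $q=1$]
The near pairs and the finitely many exceptional far pairs together give an
operator bounded on $\ell^1$. We discard them, so that all sums and suprema below
run over pairs satisfying (a)--(c). By \eqref{eq:cap}, Lemma~\ref{lem:reduce} and
homogeneity, it suffices to find a constant $C$ such that
\begin{equation}\label{eq:weak}
        \Bigl|\Bigl\{\sup_j\sum_i\mu_{i,j}*g>C\Bigr\}\Bigr|\ll\norm{g}_1
        \qquad(g\ge0).
\end{equation}
For each pair, write $g=g^{\rm hi}_{i,j}+g^{\rm mid}_{i,j}+g^{\rm lo}_{i,j}$,
restricting $g$ respectively to the sets
\[
        \{g>2^{j-i}\},\qquad
        \{i^{-8}2^{j-i}<g\le2^{j-i}\},\qquad
        \{g\le i^{-8}2^{j-i}\}.
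\]

\medskip\noindent\emph{High values.}
By (a), the support of $\mu_{i,j}$ has at most $2^{j-i+1}m_i$ points. So all the
functions $\mu_{i,j}*g^{\rm hi}_{i,j}$ vanish outside a set of size at most
\[
        \sum_im_i\sum_j2^{j-i+1}|\{g>2^{j-i}\}|\ll\norm{g}_1.
\]

\medskip\noindent\emph{Middle values.}
For fixed $i$, each value of $g$ is a middle value for $O(\log i)$ indices $j$.
Hence
\[
        \sum_{i,j}\norm{\mu_{i,j}*g^{\rm mid}_{i,j}}_1
        \ll\norm{g}_1\sum_im_i\log i\ll\norm{g}_1.
\]

\medskip\noindent\emph{Low values.}
Let $G=\{Mg\le1\}$, whose complement has size $O(\norm{g}_1)$. On $G$ we have
$\sum_i(\E\mu_{i,j})*g\ll1$. It remains to treat the $\sigma_{i,j}$, and we claim
that
\begin{equation}\label{eq:low}
        \sum_j\norm{\sigma_{i,j}*g^{\rm lo}_{i,j}}_{\ell^2(G)}^2
        \ll i^{-4}\norm{g}_1.
\end{equation}
Summing a geometric series at each point gives
\begin{equation}\label{eq:geom}
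        \sum_j2^{i-j}\norm{g^{\rm lo}_{i,j}}_2^2\le2i^{-8}\norm{g}_1.
\end{equation}
By (b) and \eqref{eq:geom}, the terms with $j\le8i$ contribute
$O(i^{-7}\norm{g}_1)$ to \eqref{eq:low}.

Let $j>8i$, and let $\gamma$ be the restriction of $g^{\rm lo}_{i,j}$ to the points
within distance $2^j$ of $G$. Replacing $g^{\rm lo}_{i,j}$ by $\gamma$ does not
change the convolution on $G$. By the definition of $G$, every $y$ in the support
of $\gamma$ satisfies $\sum_{|y'-y|\le2^j}g(y')\ll2^j$. Also
$\norm{\sigma_{i,j}}_2^2\le\norm{\sigma_{i,j}}_\infty\norm{\sigma_{i,j}}_1\ll2^{i-j}$.
Expanding the square and using (c), we obtain
\begin{align*}
        \norm{\sigma_{i,j}*\gamma}_2^2
        &\le\norm{\sigma_{i,j}}_2^2\norm{\gamma}_2^2
          +2^{-9j/8}\sum_{|y-y'|\le2^j}\gamma(y)\gamma(y')\\
        &\ll2^{i-j}\norm{g^{\rm lo}_{i,j}}_2^2+2^{-j/8}\norm{g}_1.
\end{align*}
By \eqref{eq:geom}, the sum over $j>8i$ is $O((i^{-8}+2^{-i})\norm{g}_1)$. This
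proves \eqref{eq:low}.

It follows that $\sum_i\sup_j|\sigma_{i,j}*g^{\rm lo}_{i,j}|$ has $\ell^2(G)$ norm
$O(\norm{g}_1^{1/2})$. Chebyshev's inequality for this function and Markov's
inequality for the middle values complete the proof of \eqref{eq:weak}.
\end{proof}

\section{Further questions}\label{sec:questions}

Theorem~\ref{thm:edge} closes the edge $p=1$, but it says nothing about the pairs
with $1<p<\infty$ that lie outside the range of \cite{DLTT,De}. A spike block of
height $H$ gains only a power of $\log H$, whereas a counterexample with $p>1$
would need a power of $H$.

For general systems we do not know whether the exponent $1/(2q)$ in
Theorem~\ref{thm:edge}(b) is optimal. In particular, our example leaves open the
return times theorem for $f\in L\log L$ and $g\in L^1$. For independent weights
and $q=1$, Theorem~\ref{thm:moment} gives the optimal moment condition, but not an
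exact criterion on the law.

Finally, the function $g$ in our construction is chosen after the point $x$. The
argument therefore does not apply to the double recurrence averages
$N^{-1}\sum_{n\le N}f(T^nx)g(T^{2n}x)$. It is natural to ask whether these can
diverge for $f\in L^1$ and $g\in L^q$ with $1<q<\infty$.

\end{document}
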